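\documentclass[10pt,a4paper]{article}
\usepackage{amsthm,amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{lmm}[thm]{Lemma}
\newtheorem{crl}[thm]{Corollary}
\newtheorem{prp}[thm]{Proposition}
\numberwithin{equation}{section}
\def\PP{{\mathbb P}}\def\QQ{{\mathbb Q}}\def\RR{{\mathbb R}}\def\ZZ{{\mathbb Z}}
\def\cB{{\cal B}}\def\cC{{\cal C}}\def\cE{{\cal E}}\def\cF{{\cal F}}
\def\cH{{\cal H}}\def\cK{{\cal K}}\def\cL{{\cal L}}\def\cM{{\cal M}}
\def\cN{{\cal N}}\def\cO{{\cal O}}\def\cP{{\cal P}}\def\cS{{\cal S}}
\def\ot{\otimes}\def\s{\sigma}\def\T{\Theta}\def\La{\Lambda}
\def\RH{R{\cal H}om}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{Linear systems of degree two on holomorphic symplectic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
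\maketitle

\section{Introduction}
Every $K3$ surface with an ample divisor of square $2$ is a double plane. This is
a case of the theorems of Mayer and Saint-Donat~\cite{mayer,sd}, which need no
genericity assumption: a linear system on a $K3$ behaves well unless the Picard
lattice contains a class with prescribed small invariants. We prove a theorem of
this kind in higher dimensions.

Fix $n\ge 2$. A {\sl degree-$2$ pair} $(X,H)$ consists of an irreducible
symplectic manifold $X$ deformation equivalent to $(K3)^{[n]}$ and an ample line
bundle $H$ whose class $h$ has square $2$ for Beauville's form. The {\sl
divisibility} of $h$, i.e.~the positive generator of $(h,H^2(X;\ZZ))$, is $1$ or
$2$. Let $\varphi_H\colon X\dashrightarrow |H|^{\vee}$ be the associated map.
O'Grady's L Conjecture (Conj.~1.2 of~\cite{og}) predicts that for the generic pair
$\varphi_H$ is a morphism of degree $2$ onto its image, and that the covering
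involution acts on $H^2(X)$ as the reflection in the span of $h$. He proved it for
one component of the moduli space when $n\le 4$, by means of moduli spaces of
rank-$2$ sheaves (Prop.~5.1 of~\cite{og}; see~\cite{epw} for $n=2$).

It is now known that every degree-$2$ pair has a regular involution $\iota$
inducing this reflection, and that
\begin{equation}\label{inv}
\varphi_H\circ\iota=\varphi_H ,
\end{equation}
see \S4 of Debarre's survey~\cite{deb} and \S1.1 of~\cite{fmos}. In divisibility
$1$ the generic $|H|$ is base-point free~\cite{deb}. In divisibility $2$, which
occurs when $4$ divides $n$, the conjecture fails. Indeed, by \S1.1
of~\cite{fmos}, $\iota$ acts trivially on $H^0(X;H)$ and by $-1$ on the fibres of
$H$ along one component of its fixed locus, so that component consists of base
points. For $n=4$ the pairs of divisibility $2$ are the eightfolds of Lehn, Lehn,
Sorger and van Straten, and $\varphi_H$ has degree $72$ (\S3.6.3 and Prop.~B.12
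of~\cite{deb}).

Our aim is to say which individual pairs behave well. Let
$\La\supset H^2(X;\ZZ)$ be Markman's Mukai lattice (\S9 of~\cite{survey}). It is
even and unimodular of signature $(4,20)$, and $H^2(X;\ZZ)=v^{\bot}$ for a
primitive class $v$ of type $(1,1)$. We write $q(u)=(u,u)$; thus $q(v)=2n-2$. Let
$N\subset\La$ be the lattice of integral $(1,1)$-classes.

\begin{dfn}
A degree-$2$ pair is {\sl modular} if $N$ contains a non-zero isotropic vector.
\end{dfn}

Moduli spaces of stable sheaves or complexes on twisted $K3$ surfaces are modular.
So is every pair of Picard number at least $4$, by Meyer's theorem.

\begin{thm}\label{main}
For each $n\ge 2$ there is a finite set $\cS_n$ of isomorphism classes of
degree-$2$ pairs, none of them modular, such that every degree-$2$ pair of
dimension $2n$ outside $\cS_n$ has the following properties.
\begin{itemize}
\item[(1)] The map $\varphi_H$ has degree $2$ onto its image, with covering
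involution $\iota$, except in two cases:
\begin{itemize}
\item[(a)] $X=S^{[2]}$ for a smooth quartic $S\subset\PP^3$ without lines, and $H$
is the Pl\"ucker polarization (the degree is $6$);
\item[(b)] $n=4$ and $h$ has divisibility $2$ (the degree is $72$).
\end{itemize}
\item[(2)] If $|H|$ has a base point then there is $a\in N$ with
\begin{equation}\label{bad}
(a,h)=1,\qquad q(a)\ge 2,\qquad 0<(a,v)\le n-1 .
\end{equation}
\end{itemize}
\end{thm}

The existence of a solution of~(\ref{bad}) does not depend on the signs of $v$ and
$h$: replace $a$ by $\pm(h-a)$. In divisibility $2$ the class $(v+h)/2$ is a
solution.

\begin{crl}\label{divone}
In divisibility $1$, the pairs for which~(\ref{bad}) has a solution form a finite
union of Heegner divisors, which is empty if $n\le 5$. For every pair of
divisibility $1$ outside these divisors, outside $\cS_n$ and not of type~(a),
$\varphi_H$ is a finite morphism of degree $2$ onto its image.
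\end{crl}

Thus in divisibility $1$ the L Conjecture holds on an open set which is explicit
up to finitely many points. For the moduli spaces considered in~\cite{og} we get a
statement valid in every rank.

\begin{crl}\label{allranks}
Let $S$ be a $K3$ surface with an ample divisor $D$. Let $\ell\in NS(S)$ be such
that $\ell\cdot D$ is positive and divides $c\cdot D$ for all $c\in NS(S)$. Let
$v=(r,\ell,r)$, with $r\ge 2$ and $4\le q(v)\le 4r-2$. Let $X$ be the moduli space
of $D$-stable sheaves with Mukai vector $v$, and $H$ the ample line bundle of
Cor.~4.15 of~\cite{og}. Then $\varphi_H$ is a morphism of degree $2$ onto its
image.
\end{crl}

Two points are left open. We expect that $\cS_n$ is empty, but we do not prove it.
We also do not know whether base points really occur along the Heegner divisors of
Corollary~\ref{divone} when $n\ge 6$.

In Section~\ref{dual} we attach to a modular pair the fourfold $M$ of stable
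objects of class $h$. Each $x\in X$ defines a theta divisor $\T_x\subset M$; for
$M=S^{[2]}$ this is the Strange duality pairing in \S5.3 of~\cite{og}. In
Section~\ref{degree} we show that, outside cases~(a) and~(b), the generic $\T_x$
is nodal, and that its nodes determine the symplectic form of $X$ up to sign. This
gives Item~(1). Unwanted singularities are excluded by an analogue of the Hecke
curves of Narasimhan and Ramanan~\cite{nr}. In Section~\ref{base} we prove
Item~(2). The argument uses objects similar to Raynaud's bundles~\cite{ray},
together with Markman's rank-$2$ sheaf on $M\times M$~\cite{bb}.
Section~\ref{finite} passes from modular pairs to all but finitely many pairs, and
contains the proofs of the corollaries.

\section{The dual fourfold}\label{dual}
\subsection{Known results}\label{known}
Let $N_0:=N\cap h^{\bot}$; it has exactly one positive direction. The description
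of the nef cone (Thm.~12.1 of~\cite{bm}, Thm.~1 of~\cite{bht}) and the ampleness
of $H$ give
\begin{equation}\label{ample}
|(u,v)|>n-1\quad\text{for all $u\in N_0\setminus\{0\}$ with $q(u)\ge -2$.}
\end{equation}
We use two results from~\cite{survey} (Thm.~1.3 and \S9). The first is the Torelli
theorem: two degree-$2$ pairs are isomorphic if some Hodge isometry of their Mukai
lattices matches the classes $\pm v$ and the classes $\pm h$. The second concerns
a prime divisor of negative square on a deformation of $(K3)^{[2]}$. Its class is
$e$ with $q(e)=-2$ and $e$ of divisibility $1$, or $2e$ with $q(e)=-2$ and $e$ of
divisibility $2$.

{\sl From now until the end of Section~\ref{base} the pair $(X,H)$ is modular.}
Then $\La$ is Hodge isometric to the Mukai lattice of a projective twisted $K3$
surface $(S,\alpha)$ (Lemma~2.6 of~\cite{huy}). We write $[G]\in N$ for the Mukai
vector of $G\in D^b(S,\alpha)$, so that $\chi(G,G')=-([G],[G'])$. For families of
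objects, $\RH$ always includes push-forward along $S$. The following results, due
to Bridgeland, Yoshioka, Bayer, Macr\`i and others, are in \S\S2--4 of~\cite{bm}.
\begin{itemize}
\item Consider the charges $Z=(e_1+ie_2,\cdot)$, where $e_1,e_2\in N_{\RR}$ is a
positively oriented basis of a positive plane orthogonal to no $(-2)$-class of
$N$. A distinguished component of the space of stability conditions is a covering
space of the set of these charges. Stable objects satisfy $q([G])\ge -2$.
\item Let $u\in N$ be primitive with $q(u)\ge-2$, and assume that no object of
class $u$ is strictly semistable. Then stable objects of class $u$ exist. If
$q(u)\ge 2$ their moduli space is a projective deformation of
$(K3)^{[q(u)/2+1]}$. If $\cal U$ is the universal family, then
$w\mapsto c_1(\RH(w,{\cal U}))$ is a Hodge isometry from $u^{\bot}$ onto $H^2$ of
the moduli space. It is inverse to Markman's embedding, and it maps
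$(e_1,u)e_2-(e_2,u)e_1$ to an ample class.
\end{itemize}
Universal families may be twisted. We regard them as complexes on
$\mu_m$-gerbes, so that they have Atiyah classes and rational Chern characters.

\subsection{The theta divisor}
The hyperplanes $u^{\bot}$, where $0\ne u\in\frac12N_0$ and $q(u)\ge-\frac52$, are
locally finite in the positive cone of $N_0\ot\RR$. Hence there is a rational
$\omega$ near $v$ in this cone such that for all these $u$
\begin{equation}\label{omega}
(u,\omega)\ne0,\qquad\text{and}\qquad (u,\omega)>0\ \Rightarrow\ (u,v)\ge0 .
\end{equation}
Together with~(\ref{ample}) this gives
\begin{equation}\label{gap}
u\in N_0,\quad q(u)\ge-2,\quad (u,\omega)>0\quad\Longrightarrow\quad (u,v)>n-1 .
\end{equation}
Change the sign of $h\in\La$ if necessary, so that $h,v$ is positively oriented.
Lift the charges $(h+i\omega',\cdot)$, for $\omega'$ in the segment $[v,\omega]$,
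to a path of stability conditions.

Along this path no object of class $v$ is strictly semistable. Indeed each stable
factor would have a class $u\in N_0$ with $(u,v)>n-1$, whereas $q(v)=2n-2$. So the
moduli space for $v$ is constant, and $-h$ defines an ample class on it. By the
Torelli theorem this polarized variety is $(X,H)$.

For $\omega'\ne v$ no object of class $h$ is strictly semistable. Indeed the class
$u$ of a stable factor would have $(u,h)=1$ and $(u-h/2,\omega')=0$,
contradicting~(\ref{omega}). Let $M$ be the moduli space for $h$. It is a
deformation of $(K3)^{[2]}$, and we identify $H^2(M;\ZZ)$ with $h^{\bot}$. The
classes $\omega'\ne v$ are ample on $M$. Hence $v$ is the class of a nef and big
line bundle $L$.

We fix the stability condition with charge $(h+i\omega,\cdot)$ and denote its
slicing by $\cP$. Points $x\in X$ correspond to stable objects $E_x$ of phase
$1/2$, and points $y\in M$ to stable objects $F_y$ of phase $0$. Let $\cE,\cF$ be
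the universal families, and let
$$\Phi:=\RH(\cF,\cdot)$$
be the functor from $D^b(S,\alpha)$ to twisted complexes on $M$. We normalize
Chern characters of twisted objects on $M$, multiplying by the exponential of a
rational divisor class, so that $c_1(\Phi(h))=0$. Then for $u\in\La$
\begin{equation}\label{chern}
\operatorname{rk}\Phi(u)=-(u,h),\qquad c_1(\Phi(u))=-u+\tfrac12(u,h)h .
\end{equation}

By stability and Serre duality $\Ext^i(F_y,E_x)=0$ for $i\ne0,1$, and
$\chi(F_y,E_x)=0$. Thus $\RH(\cF,\cE)$ is locally a map between bundles of equal
rank, placed in degrees $0$ and $1$. Its determinant is a section of
$H\boxtimes L$ on $X\times M$. Let $\T_x\subset M$ be the zero scheme of its
restriction to $\{x\}\times M$. Its support is $\{y\,|\,\Hom(F_y,E_x)\ne0\}$. If
$x$ is a base point of $|H|$ then $\T_x=M$. Otherwise $\T_x$ depends only on
$\varphi_H(x)$.

\subsection{Recovering an object from its transform}
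When $M$ is a Hilbert scheme the next lemma follows from the work of
Addington~\cite{add} and Markman--Mehrotra~\cite{mm}. We need it for every $M$.

\begin{lmm}\label{faithful}
Let $E_1,E_2$ correspond to points of $X$. If $\Phi(E_1)\cong\Phi(E_2)$ then
$E_1\cong E_2$.
\end{lmm}
\begin{proof}
Let $P_i:=\Phi(E_i)$ and $\cB:=\RH(\cF,\cF)$, complexes on $M$. Serre duality
gives a Casimir element $\cO_M\to\cB\ot\cB[2]$. Let it act on $P_1\ot P_2$ by
precomposition, and then exchange the factors. We obtain a morphism
$c_{12}\colon P_1\ot P_2\to P_2\ot P_1[2]$. We claim that
\begin{equation}\label{casimir}
c_{12}=\sum_k\pm\,\Phi(\xi_k)\ot\Phi(\xi^k),
\end{equation}
where $\xi_k$ and $\xi^k$ are Serre dual homogeneous bases of $\Ext^{*}(E_1,E_2)$
and $\Ext^{*}(E_2,E_1)$. To see this let $P_i':=\RH(E_i,\cF)=P_i^{\vee}[-2]$, and
view both sides as morphisms $P_1\ot P_2\ot P_1'\ot P_2'\to\cO_M[-2]$. Writing
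$f_i,g_i$ for the arguments in $P_i,P_i'$, the left side is
$\tr((g_2f_2)(g_1f_1))$ and the right side is $\tr((f_1g_2)(f_2g_1))$. They agree,
with the usual sign rule, by associativity of composition and cyclicity of the
trace.

The cohomology sheaves of $\cB$ are $\cO_M,T_M,\cO_M$. Consider the map
$$\cO_M\oplus T_M[-1]\oplus\cO_M[-2]\longrightarrow\cB$$
given by the unit, the Atiyah class of $\cF$ in the direction of $M$, and the
square of this class contracted with the Poisson bivector of $M$. It is an
isomorphism, by the Kodaira--Spencer isomorphism and Mukai's formula for the
symplectic form. Since $E_i$ is constant along $M$, the Atiyah class of $\cF$ acts
on $P_i$ as minus the Atiyah class of $P_i$. Atiyah classes are functorial, so
every isomorphism $P_1\cong P_2$ commutes with the action of $\cB$. It therefore
identifies $c_{12}$ with the morphism $c_{11}$ attached to $(E_1,E_1)$.

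Suppose that $E_1\not\cong E_2$ and $P_1\cong P_2=:P$. All the classes
in~(\ref{casimir}) then have degree $1$. The formula for $c_{11}$ consists of
products of classes of degree $1$ and of the terms $\pm1\ot e\pm e\ot1$, where $e$
is the image under $\Phi$ of a generator of $\Ext^2(E_1,E_1)$. Take the trace of
$c_{12}=c_{11}$ over the second factor. Since $H^1(\cO_M)=0$ and $P$ has rank $0$,
we get $\tr(e)\cdot\operatorname{id}_P=0$, where $\tr(e)\in H^2(\cO_M)$. Composing
with the Atiyah class and taking the trace gives $\tr(e)\cup c_1(L)=0$. As
$\Sym^2H^2(M)$ injects into $H^4(M)$, it follows that $\tr(e)=0$.

On the other hand the component of $ch_2(\RH(\cF,\cE))$ in
$H^0(\Omega^2_X)\ot H^2(\cO_M)$ has at $E_1$ the value
$(\xi,\xi')\mapsto\tr(\Phi(\xi\circ\xi'))$, up to a non-zero constant. By
Grothendieck--Riemann--Roch the K\"unneth component of $ch_2$ in
$H^2(X)\ot H^2(M)$ is induced by the Mukai pairing between $v^{\bot}$ and
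$h^{\bot}$. Hence the former component is a non-zero multiple of
$\s_X\ot\overline{\s}_M$, where $\s_X,\s_M$ are the symplectic forms. This shows
that $\tr(e)\ne0$, a contradiction.
\end{proof}

\section{The degree of the map}\label{degree}
In this section $(X,H)$ is modular and is not of type~(a) or~(b).

\subsection{Hecke curves}
Let $\cC:=\cP((-1/2,1/2])$, an abelian category. For $G\in\cC$ let
$r(G):=(h,[G])$. This is a non-negative integer, and it vanishes exactly when
$G\in\cP(1/2)$. So the stable objects of phase $1/2$ are simple in $\cC$, and
non-zero subobjects of $F_y$ have $r\ge1$.

Let $G_0,G_1\in\cC$ satisfy $[G_1]-[G_0]=v$ and $r(G_0)>0$. Suppose we are given a
pencil of maps $G_0\to G_1$, all of them injective. The cokernels are semistable
of class $v$ and define a morphism $\PP^1\to X$, which we call a {\sl Hecke
curve}. The corresponding family is the cone of
$G_0\boxtimes\cO(-1)\to G_1\boxtimes\cO$. Since $H=\det\RH(F_y,\cE)^{-1}$, the
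degree of $H$ on the curve is $r(G_0)$. In particular the morphism is not
constant.

\begin{prp}\label{petri}
Suppose that $x\in X$ lies on no rational curve, and let $y\in M$. If
$f\in\Hom(F_y,E_x)$ and $g\in\Ext^1(E_x,F_y)$ are non-zero, then $g\circ f\ne0$.
\end{prp}
\begin{proof}
Write $E=E_x$, $F=F_y$, and let
$$0\to F\overset{i}{\to}F^{+}\to E\to0$$
be the extension defined by $g$. The object $F^{+}$ has no non-zero subobject with
$r=0$, because such a subobject would meet $F$ trivially and split the extension.

Assume that $gf=0$, so that $f$ lifts to $\tilde f\colon F\to F^{+}$. No Hecke
curve passes through $x$, hence some map $\tilde f+ti$ is not injective. Its image
$G$ surjects onto $E$ and has $r(G)=1$. Let $G_0:=G\cap F$. Both $G_0$ and $G$
have $r=1$ and no non-zero subobject with $r=0$. Therefore they are stable, every
non-zero map $G_0\to G$ is injective, and $\Hom(G,G_0)=0$. Using Hecke curves once
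more we get $\dim\Hom(G_0,G)=1$. Set $a:=[G]$ and $b:=v-a=-[G_0]$. Then
$$(a,h)=1,\qquad q(a)\ge-2,\qquad q(b)\ge-2,\qquad (a,b)=\chi(G_0,G)\le1 .$$
As $G$ is a proper quotient of $F$ and $G_0$ a proper subobject, $(a,\omega)$ and
$(b,\omega)$ are positive. Apply~(\ref{omega}) to $A:=a-h/2$ and $A':=b+h/2$. It
gives $(a,v)=q(a)+(a,b)\ge0$, and similarly for $b$. Hence $q(a)\ge0$ and
$q(b)\ge0$.

Suppose that $q(a),q(b)\ge2$. Then $A,A'$ lie in the positive cone of $N_0\ot\RR$
and have squares at least $3/2$, while $(A,A')=(a,b)+1/2\le3/2$. The Hodge index
inequality forces $A=A'$ and $q(A)=3/2$. Thus $q(v)=6$ and $v+h=2a$, which is
case~(b).

Otherwise, replacing $a$ by $b+h$ if necessary, we have a class $a$ with $q(a)=0$,
$(a,h)=1$ and $0\le(a,v)\le1$. Applying~(\ref{ample}) to the $(-2)$-class $2a-h$
we get $n=2$ and $(a,v)=1$. So $a,v$ span a unimodular hyperbolic plane. We may
then identify $\La$ with the Mukai lattice of a $K3$ surface $S_0$, in such a way
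that $v=(1,0,-1)$ and $h=(1,D,1)$ with $D$ nef and $D^2=4$. Apply~(\ref{ample}) to
the vectors $(0,c,0)$, $(1,c,0)$ and $(1,c,1)$. We find that no $c\in NS(S_0)$ has
$(c^2,c\cdot D)$ equal to $(-2,0)$, $(-2,1)$, $(0,1)$ or $(0,2)$. By~\cite{sd},
$D$ embeds $S_0$ as a quartic without lines. By the Torelli theorem we are in
case~(a).

Both cases were excluded, so $gf\ne0$.
\end{proof}

\subsection{The nodes of a theta divisor}
For $(x,y)\in X\times M$ let $U:=\Hom(F_y,E_x)$ and $V:=\Ext^1(E_x,F_y)$. They
have the same dimension $k$. Serre duality identifies $T_y^{\vee}M$ with
$\Ext^1(F_y,F_y)$ and $T_x^{\vee}X$ with $\Ext^1(E_x,E_x)$. The trace pairings on
these spaces are the Poisson bivectors $\pi_M,\pi_X$, inverse to symplectic forms
$\s_M,\s_X$. Near $(x,y)$ the complex $\RH(\cF,\cE)$ is given by a $k\times k$
matrix vanishing at $(x,y)$. Up to sign, the partial differentials of its entries
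are given by
$$m\colon U\ot V\to T_y^{\vee}M,\quad f\ot g\mapsto gf,\qquad\quad
m'\colon U\ot V\to T_x^{\vee}X,\quad f\ot g\mapsto fg .$$
Let $*$ be the involution of
\begin{equation}\label{split}
\wedge^2(U\ot V)^{\vee}=(\Sym^2U^{\vee}\ot\wedge^2V^{\vee})\oplus
(\wedge^2U^{\vee}\ot\Sym^2V^{\vee})
\end{equation}
which is $+1$ on the first summand and $-1$ on the second; it exchanges the two
arguments in $U$. The identity $\tr(f_1g_1f_2g_2)=\tr(g_1f_2g_2f_1)$ says that
\begin{equation}\label{star}
(m')^{*}\pi_X=*\,(m^{*}\pi_M).
\end{equation}

\begin{prp}\label{nodes}
There is a dense open $X^0\subset X$ such that for $x\in X^0$ the scheme $\T_x$ is
a divisor with at most ordinary double points. The points of $\T_x$ have $k\le2$.
The singular ones are those with $k=2$, and at these points $m$ is an isomorphism.
\end{prp}
\begin{proof}
The conclusion of Proposition~\ref{petri} is an open condition on $x$. It holds on
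a dense open set because $X$ is not uniruled. For such $x$ the kernel of $m$
contains no non-zero decomposable tensor. The Segre variety has dimension $2k-2$,
so $m$ has rank at least $2k-1$, and $k\le2$. If $k=1$ then $\T_x$ is a smooth
divisor near $y$. If $k=2$ and $m$ is an isomorphism then $y$ is an ordinary
double point.

Suppose that $k=2$ and that $\ker m$ is spanned by a tensor $w$, necessarily of
rank two. By generic smoothness we may assume that the reduced locus $\{k=2\}$ is
smooth over $X$ at $(x,y)$. The entries of our matrix vanish on this locus, hence
$\ker m\subset\ker m'$. By~(\ref{star}), $w$ lies in the radical of both
components of $m^{*}\pi_M$ in~(\ref{split}). The radical of a non-zero element of
either summand contains only decomposable tensors. So $m^{*}\pi_M=0$. This is
impossible, because the image of $m$ has dimension $3$ and cannot be isotropic.
\end{proof}

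At a node $y$ we have $T_yM=(U\ot V)^{\vee}$, and the tangent cone of $\T_x$ is
the cone of decomposable tensors. The summands in~(\ref{split}) are spanned by the
Pl\"ucker vectors of its two families of planes. Thus $\T_x$ determines the
involution $*$ of $\wedge^2T_yM$ up to sign. We write $*_x$ for the one defined by
$E_x$.

Each node is locally a holomorphic function $y(x)$ of $x\in X^0$, with
codifferential $\pm m'\circ m^{-1}$. Hence~(\ref{star}) becomes
\begin{equation}\label{push}
dy(\pi_X)=*_x\,\pi_M .
\end{equation}

\begin{lmm}\label{orient}
Let $x_1,x_2\in X^0$. If $\T_{x_1}=\T_{x_2}$, and $*_{x_1}=*_{x_2}$ at every node,
then $x_1=x_2$.
\end{lmm}
\begin{proof}
Let $\T:=\T_{x_1}$. The complex $G_i:=\Phi(E_{x_i})[1]$ is a twisted sheaf on
$\T$, invertible away from the nodes. At a node it is the cokernel of a $2\times2$
matrix of local coordinates. So it is one of the two generators of the analytic
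local class group, and $*_{x_i}$ determines which one. Thus $G_1,G_2$ are locally
isomorphic, and $G_2\cong G_1\ot\cN$ for a line bundle $\cN$ on $\T$.

A multiple of $L$ defines a birational contraction of $M$, which is semismall
(Lemma~2.11 of~\cite{kal}). So $M\setminus\T$ is proper and semismall over an
affine variety. It therefore has the homotopy type of a CW complex of dimension at
most $4$ (Part~II, \S1.1* of~\cite{gm}). It follows that
$H^2(M;\ZZ)\cong H^2(\T;\ZZ)$; write $c_1(\cN)=\gamma|_{\T}$. Since $X$ is
connected, $0=ch_2(G_2)-ch_2(G_1)=c_1(L)\cup\gamma$, whence $\gamma=0$. Moreover
$H^1(\cO_{\T})=0$ by Kawamata--Viehweg vanishing. So $\cN$ is trivial, and
Lemma~\ref{faithful} gives $x_1=x_2$.
\end{proof}

\subsection{Proof of Item~(1) for modular pairs}
Let $\vartheta\colon X^0\to|L|$ be the map $x\mapsto\T_x$. It factors through
$\varphi_H$. By~(\ref{inv}) it suffices to prove that its generic fibre has at
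most two points.

We may assume that the nodes form a finite \'etale cover of $X^0$. This cover is
not empty: otherwise $\vartheta$ would be injective by Lemma~\ref{orient},
contradicting~(\ref{inv}). The sum $\sum y^{*}\s_M^2$ over the nodes is the trace
of a holomorphic form under a generically finite proper map. Hence it extends to
$X$, and
\begin{equation}\label{trace}
\sum y^{*}\s_M^2=c\,\s_X^2
\end{equation}
for a constant $c$. The wedge product of the two summands in~(\ref{split}) is
zero, so $(*\pi_M)^2=\pi_M^2$. By~(\ref{push}) every node satisfies
$\langle y^{*}\s_M^2,\pi_X^2\rangle=\langle\s_M^2,\pi_M^2\rangle$, and this is a
non-zero constant. Therefore $c\ne0$.

The nodes are constant along a fibre of $\vartheta$, and no non-zero tangent
vector annihilates $\s_X^2$. So~(\ref{trace}) shows that $\vartheta$ has finite
fibres.

Let $x_1,x_2$ lie in a generic fibre. We identify neighborhoods of $x_1$ and $x_2$
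by means of $\vartheta$. We obtain one germ with two symplectic forms $\s_1,\s_2$
and a single collection of functions $y$. We claim that $\s_1=\pm\s_2$.

If $n=2$ this follows from~(\ref{push}), because $dy$ is an isomorphism. Let
$n\ge3$. By~(\ref{trace}) the forms $\beta:=\s_1+\s_2$ and $\beta':=\s_1-\s_2$
satisfy $\beta\wedge\beta'=0$. Assume that both are non-zero. Multiplication by a
$2$-form of rank at least $6$ is injective on $2$-forms, so both have rank at most
$4$. If one has rank $4$, the other lies in $\wedge^2$ of its $4$-dimensional
support. In every case $2\s_1=\beta+\beta'$ has rank at most $4$, a contradiction.
This proves the claim.

If $\s_1=\s_2$ then~(\ref{push}) gives $*_{x_1}=*_{x_2}$ at all the nodes, and
$x_1=x_2$ by Lemma~\ref{orient}. So the fibre has at most two points. \qed

\section{Base points}\label{base}
In this section $(X,H)$ is any modular pair.

\subsection{Markman's sheaf}
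Let $\cK$ be the complex on $M\times M$ with fibres $R\Hom(F_y,F_z)$, and let
$\cM:=\cH^1(\cK)$. Away from the diagonal $\cM$ is locally free of rank $2$. Near
a point of the diagonal $\cK$ has the form $\cO\to\cO^4\to\cO$. The differentials
vanish on the diagonal, and their derivatives in a normal direction $\eta$ are
$1\mapsto\eta$ and $\pm\s_M(\eta,\cdot)$. As in Markman's paper~\cite{bb}, this
has two consequences.
\begin{itemize}
\item The sheaf $\cM_z:=\cH^1(\Phi(F_z))$ is locally free away from $z$ and has
depth $2$ at $z$. So it is reflexive, and $z$ is its only singular point.
\item $\cM$ extends to a vector bundle on the blow-up of the diagonal. Its
restriction to the exceptional divisor $\PP(T_M)$ is $\lambda^{\bot}/\lambda$,
where $\lambda\subset T_M$ is the tautological line bundle.
\end{itemize}
With our normalization Grothendieck--Riemann--Roch gives $c_1(\cM)=0$ and
$$c_2(\cM)=\kappa\ot1+1\ot\kappa+q^{-1},$$
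where $\kappa\in H^4(M)$ and $q^{-1}\in H^2(M)\ot H^2(M)$ is dual to $q$.
Restricting $\cK$ to the diagonal $\Delta$ we get
$2\kappa+q^{-1}|_{\Delta}=c_2(M)$. On a deformation of $(K3)^{[2]}$ the integrals
of $\xi^4$, $c_2(M)\xi^2$ and $q^{-1}|_{\Delta}\,\xi^2$ are $3q(\xi)^2$,
$30q(\xi)$ and $25q(\xi)$. Thus
\begin{equation}\label{kappa}
\int_M\kappa\,\xi^2=\tfrac52\,q(\xi),\qquad\xi\in H^2(M).
\end{equation}
The next lemma is close to the stability theorem of~\cite{nat}, which concerns
moduli spaces of sheaves and the product $M\times M$.

\begin{lmm}\label{lines}
Let $z\in M$ be very general, and let $\cL\subset\cM_z$ be a saturated subsheaf of
rank one. Let $A:=-c_1(\cL)$. Then
\begin{equation}\label{half}
A+h/2\in N,\qquad q(A)\ge-\tfrac12,\qquad (A,\omega)>0,\qquad
(A,v)>\tfrac12(n-1).
\end{equation}
In particular $\cM_z$ is $\omega$-slope-stable.
\end{lmm}
\begin{proof}
The sheaf $\cL$ is a twisted line bundle. Choose $u\in\La$ with $(u,h)=1$. The
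topological $K$-class $\Phi(u)\ot\cL^{-1}$ is untwisted, so its first Chern class
$-u+h/2-A$ is integral. This gives the first assertion. It implies that $A\ne0$
and $q(A)\in-\frac12+2\ZZ$.

There are only countably many twisted line bundles on $M$, and $z$ is very
general. So, by generic base change, the map $\cL\to\cM_z$ extends over a Zariski
neighborhood of $z$. Saturating, we get a subsheaf $\cL\boxtimes\cL_1\subset\cM$.
Let $A_1:=-c_1(\cL_1)$. The zero scheme of this inclusion off the diagonal defines
an effective $6$-dimensional cycle $W$ on $M\times M$, with
$$[W]=c_2(\cM)+(A\ot1+1\ot A_1)^2 .$$

Let $\Omega:=\s_M\boxtimes\s_M^2$. The integral of
$\Omega\wedge(\overline{\s}_M^2\boxtimes\overline{\s}_M)$ over $W$ is not zero,
because only the term $q^{-1}$ contributes to it. So $\Omega$ does not vanish
identically on $W$, and $\int_W\Omega\wedge\overline{\Omega}>0$.
By~(\ref{kappa}) the last integral is a positive multiple of $\frac52+q(A)$. Hence
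$q(A)\ge-\frac12$.

Let $\omega_I$ be the Ricci-flat K\"ahler form whose class is the multiple of
$\omega$ of square $1$. Set $d:=(A,\omega_I)$ and $d_1:=(A_1,\omega_I)$. Saturate
$\cL\boxtimes\cL_1$ on the blow-up of the diagonal, and restrict to $\PP(T_M)$.
For some integer $j$ we get a non-zero map
$\cL\ot\cL_1\to\lambda^{j}\ot(T_M/\lambda)$. The direct image of the target on $M$
is a bundle associated to $T_M$, so it is Hermite--Einstein of degree $0$. It
follows that $d+d_1\ge0$.

Let $\omega_J$ be a second K\"ahler form of the hyperk\"ahler metric, with class
orthogonal to $H^{1,1}(M)$. For $t>0$ the forms $\omega_I\ot1+t\ot\omega_I$ and
$\omega_J\ot1+t\ot\omega_J$ are K\"ahler forms of the same product metric.
Wirtinger's inequality gives
$$0\le\int_W(\omega_I\ot1+t\ot\omega_I)^6-\int_W(\omega_J\ot1+t\ot\omega_J)^6
=90t^2\left(d^2t^2+4dd_1t+d_1^2\right).$$
Here the contributions of $c_2(\cM)$ cancel, because $q(\omega_I)=q(\omega_J)$. If
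$d<0$ then $d_1>0$, and the right side is negative for $t=-d_1/d$. So $d\ge0$, and
$d>0$ by~(\ref{omega}). The last inequality in~(\ref{half}) is~(\ref{gap}) applied
to $2A$.
\end{proof}

\subsection{Objects without theta divisor}
We call $E\in\cP(1/2)$ {\sl degenerate} if $\Hom(F_y,E)\ne0$ for all $y\in M$. In
that case
$$K(E):=\cH^0(\Phi(E)),\qquad K'(E):=\cH^1(\Phi(E))^{\vee}$$
are reflexive twisted sheaves of the same positive rank. By~(\ref{chern})
\begin{equation}\label{sum}
[E]=-c_1(K(E))-c_1(K'(E))+D_0,
\end{equation}
where $D_0$ is the effective divisor defined by the torsion of $\cH^1(\Phi(E))$.

The two sheaves play symmetric roles. Pass to the opposite category
$D^b(S,\alpha^{-1})$, replace each phase $\phi$ by $1-\phi$, and replace $F_y$ by
$F_y[1]$. This exchanges $K(E)$ with $K'(E)$, and $\cM_z$ with its dual.

\begin{lmm}\label{raynaud}
Let $K$ be a twisted coherent sheaf on $M$, and let $z\in M$.
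\begin{itemize}
\item[(1)] If $\Hom(K,\Phi(E))\ne0$ for some $E\in\cP(1/2)$, then
$\Hom(K,\cM_z)\ne0$.
\item[(2)] If this holds for two non-isomorphic stable objects of phase $1/2$,
then $\dim\Hom(K,\cM_z)\ge2$.
\end{itemize}
\end{lmm}
\begin{proof}
Let $R$ be the image of $K$ under the left adjoint of $\Phi$. For
$G\in\cP(\le1/2)$ the complex $\Phi(G)$ is locally a complex of bundles in
non-negative degrees. So $\cH^0(\Phi(G))$ is torsion-free, and its rank is the
minimum of $\dim\Hom(F_y,G)$. If $G\in\cP(\le0)$ this minimum is $0$, and hence
$\Hom(R,G)=\Hom(K,\Phi(G))=0$. It follows that $R\in\cP(>0)$.

Let $R\to R_0$ be the Harder--Narasimhan truncation with phases in $(0,1/2]$.
Every map from $R$ to an object of $\cP(1/2)$ factors through it. So the adjoint
map $K\to\Phi(R_0)$ is not zero, and therefore $\Hom(F_z,R_0)\ne0$. By comparison
of phases $\Ext^1(R_0,F_z)$ injects into $\Hom(R,F_z[1])=\Hom(K,\cM_z)$.
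Riemann--Roch gives
$$\dim\Ext^1(R_0,F_z)=r(R_0)+\dim\Hom(F_z,R_0)\ge r(R_0)+1 .$$
This proves~(1), and also~(2) if $r(R_0)>0$.

If $r(R_0)=0$ and $E,E'$ are as in~(2), then $R_0\to E\oplus E'$ is a surjection
in $\cP(1/2)$. Thus $\Ext^1(E\oplus E',F_z)$ injects into $\Ext^1(R_0,F_z)$. It
has dimension at least $2$, because $E$ and $E'$ are degenerate.
\end{proof}

\begin{prp}\label{decomp}
Let $E\in\cP(1/2)$ be degenerate, with $([E],v)\le2n-2$, and let $z$ be very
general. Then $[E]=A+A'$, where $A$ and $A'$ satisfy~(\ref{half}). Moreover $K(E)$
contains a twisted line bundle with $c_1=-A$ which embeds in $\cM_z$ as a
saturated subsheaf. The same holds for $K'(E)$, $A'$ and $\cM_z^{\vee}$.
\end{prp}
\begin{proof}
Apply Lemma~\ref{raynaud} to $K(E)$, then to the kernel of the resulting map, and
so on. We get a filtration of $K(E)$ by reflexive subsheaves whose graded pieces
embed in $\cM_z$. For a piece of rank $2$ the class $-c_1$ is effective or zero.
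For a piece of rank $1$ it is the sum of such a class and a class
satisfying~(\ref{half}).

Let $K_0$ be the smallest non-zero term of the filtration. We claim that
$c_1(K_0)\ne0$. Otherwise $K_0\cong\cM_z$, and Lemma~\ref{raynaud} gives a
non-zero map $\cM_z\to\cM_{z'}$ for a very general $z'\ne z$. Both sheaves are
reflexive and stable of degree $0$, so this map is an isomorphism. But their
singular points differ. This proves the claim.

Argue likewise for $K'(E)$ and use~(\ref{sum}). We find that $[E]$ is a sum of $i$
classes of prime divisors and $j$ classes satisfying~(\ref{half}). The number $j$
is even because $K(E)$ and $K'(E)$ have the same rank, and $i+j\ge2$ by the claim.

By Subsection~\ref{known} the class of a prime divisor is a positive multiple of
an integral class of square at least $-2$. By~(\ref{gap}) its product with $v$
exceeds $n-1$. Hence
$$2n-2\ge([E],v)>(i+j/2)(n-1),$$
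which forces $i=0$ and $j=2$. The two summands come from the smallest terms of the
two filtrations. These terms are therefore saturated of rank one in $\cM_z$ and
$\cM_z^{\vee}$.
\end{proof}

\subsection{Proof of Item~(2) for modular pairs}
Let $x$ be a base point. Then $E_x$ is degenerate, and Proposition~\ref{decomp}
gives $v=A+A'$. By symmetry we may assume that $(A,v)\le n-1$. The class
$a:=A+h/2$ satisfies~(\ref{bad}) unless $q(A)=-\frac12$, so we must exclude this
value.

Assume that $q(A)=-\frac12$ and let $\delta:=2A$. It is a $(-2)$-class of
divisibility $2$ in $H^2(M;\ZZ)$, and $0<(\delta,v)\le2n-2$. It is not effective.
Indeed an effective divisor of this class would be prime by~(\ref{gap}), and
Subsection~\ref{known} rules this out.

Again by~(\ref{gap}), no object of class $\delta$ is strictly semistable. So there
is a stable $E'\in\cP(1/2)$ of class $\delta$. It is degenerate, since otherwise
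the determinant of $\Phi(E')$ would define an effective divisor of class $\delta$.
Proposition~\ref{decomp} gives $\delta=B+B'$. The class $u:=B-A=A-B'$ lies in
$N_0$ and satisfies
$$2q(u)=q(B)+q(B')-2q(A)\ge0,\qquad |(u,v)|<\tfrac12(n-1).$$
By~(\ref{ample}) we have $u=0$.

Let $\cL\subset K(E_x)$ be the twisted line bundle with $c_1=-A$. We have just
shown that it also embeds in $K(E')$. By Lemma~\ref{raynaud},
$\dim\Hom(\cL,\cM_z)\ge2$. One of these maps has saturated image. Its wedge
product with a linearly independent one is then a non-zero section of the line
bundle of class $\delta$. This is a contradiction. \qed

\section{From modular pairs to all pairs}\label{finite}
\subsection{Proof of Theorem~\ref{main}}\label{density}
Let $T:=\{h,v\}^{\bot}\subset\La$, a lattice of signature $(2,20)$. Suppose that
$a$ satisfies~(\ref{bad}), and let $a_T$ be its projection to $T_{\QQ}$. Then
$(2n-2)a_T$ is integral and
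$$q(a_T)=q(a)-\frac12-\frac{(a,v)^2}{2n-2}\ge\frac{4-n}{2}.$$
If $a_T=0$ then $h$ has divisibility $2$. Otherwise $q(a_T)<0$, and $q(a_T)$ takes
finitely many values. So in divisibility $1$ the solvability of~(\ref{bad})
defines a finite union of Heegner divisors. In divisibility $2$ there is always a
solution.

All degree-$2$ pairs of dimension $2n$ occur in a family over a scheme of finite
type (\S1 of~\cite{og}). The degree of $\varphi_H$ is a constructible function on
this scheme. Having a base point, being of type~(a) or~(b), and the solvability
of~(\ref{bad}) are constructible conditions. Hence the locus $\Sigma$ where~(1)
or~(2) fails is constructible. By Sections~\ref{degree} and~\ref{base} it contains
no modular pair. Let $\cS_n$ be the set of isomorphism classes occurring in
$\Sigma$.

Suppose that $\cS_n$ is infinite. By the local Torelli theorem there is a disc in
$\Sigma$ on which the period $p(s)\in T\ot{\mathbb C}$ is not projectively
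constant. The real vectors of $T$ orthogonal to $p(0)$ form a negative definite
space. The orthogonal complement of this space contains only two isotropic lines.
So there is $w_0\in T_{\RR}$ with $q(w_0)=-2$ such that the holomorphic function
$(w_0,p(s))$ vanishes at $0$ but not identically.

The quadric $\{q=-2\}$ has a rational point, so its rational points are dense
among its real points. For a rational point $w$ close to $w_0$, the function
$(w,p(s))$ has a zero by Hurwitz's theorem. At this zero $h+w$ is a rational
isotropic class of type $(1,1)$. We have found a modular pair in $\Sigma$, a
contradiction. \qed

\subsection{Proofs of the corollaries}
\noindent{\bf Proof of Corollary~\ref{divone}.}
By Theorem~\ref{main} and Subsection~\ref{density}, only the assertion about
$n\le5$ remains. Let $a$ satisfy~(\ref{bad}), and let $u:=v+h-2a\in N_0$. Then
$$q(u)=2n-4+4q(a)-4(a,v)\ge8-2n\ge-2 .$$
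By~(\ref{ample}) applied to $2a-h$ we have $2(a,v)>n-1$. Hence
$0\le(u,v)<n-1$. Applying~(\ref{ample}) again we get $u=0$, so $h$ has
divisibility $2$. \qed

\medskip
\noindent{\bf Proof of Corollary~\ref{allranks}.}
The pair is modular, $n\ge3$, and $h=\pm(1,0,-1)$. Suppose that $a$
satisfies~(\ref{bad}), and let $c\in NS(S)$ be its component in $H^2(S)$. The
classes $A=a-h/2$ and $v-A$ have positive square and pair positively with $v$. So
does $(0,D,0)\in N_0$. All three lie in the positive cone of $N_0\ot\RR$, whence
$c\cdot D>0$ and $(\ell-c)\cdot D>0$. This contradicts the hypothesis on
$\ell\cdot D$. Thus~(\ref{bad}) has no solution. In particular we are not in
case~(b), and Theorem~\ref{main} gives the result. \qed

\end{document}
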